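\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Ergodicity of Hard Balls in Arbitrary Convex Polygons and Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the ergodicity of any number $N\ge2$ of hard discs in any convex polygon, on each connected component of the energy surface and for all but finitely many values of their common radius. In every dimension we prove the ergodicity of $N$ hard balls in any convex polytope whose inradius is more than $2N-1$ times their radius. The masses of the balls and the angles of the container are arbitrary.
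\end{abstract}
\maketitle

\section{Introduction}

The Boltzmann--Sinai hypothesis predicts that a gas of elastic hard balls is ergodic once the obvious integrals are fixed. On flat tori its proof was completed by Sim\'anyi \cite{S09,S13}. Much less has been published about a gas kept between walls. Apart from tables in which every ball stays in its own cell \cite{BLPS}, ergodicity is known for two balls in a box \cite{S99} and, by the work of B\'alint and Troubetzkoy \cite{BT}, for two discs in the four integrable polygons. For more balls in a box, Smirnov \cite{Sm} has recently excluded additional first integrals that are polynomial in the velocities. The proofs in \cite{S99,BT} unfold the container to a torus. B\'alint and Troubetzkoy ask what happens in other polygons, starting with the rational ones \cite[Section 5.1]{BT}.

We answer this question for all convex polygons, rational or not, and for any number of discs. Our main result (Theorem~\ref{main}) is that $N\ge2$ discs of radius $r$ and arbitrary masses in a convex polygon are ergodic on each connected component of the energy surface, with the possible exception of finitely many values of $r$. There is no restriction on the density. The same proof gives the ergodicity of $N$ balls in any convex polytope of any dimension, if $(2N-1)r$ is less than its inradius. We do not prove hyperbolicity or mixing.

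The classical strategy rests on the local ergodic theorem of Sinai and Chernov \cite{SC}. It requires their Ansatz, and also a proof that the non-sufficient points do not separate the phase space. Both are hard to check in a non-integrable polygon, where the vertices cut trajectories without creating any hyperbolicity. We use neither. Instead we work directly with the distributional derivatives of an invariant function. We first show that these vanish in every direction that is not neutral for some finite orbit segment: they are finite measures, and recurrence is then incompatible with their growth along the flow. This is done by induction on the dimension of the neutral space. It follows that two colliding balls can be frozen into a molecule, which moves as a rigid body without changing the invariant function. We fuse molecules one after another until a single body is left. That body is a point billiard in a polytope, which is handled by an energy identity.

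Several ingredients come from earlier work. Weighting singularities by the number of returns to a hyperbolic region is the idea of the tail bound in \cite{SC}. The growth of invariant hypersurfaces is due to Chernov and Sim\'anyi \cite{CS07}, who also removed the Ansatz for planar billiards \cite{CS10}; see the preprint \cite{S03} for the same aim in higher dimension. Neutral translations are used throughout Sim\'anyi's work, for example in \cite{S02}. The divergence of the unstable part of a vector field is familiar from linear response theory \cite{R,NT}. Theorem~\ref{flat} on point billiards is contained in \cite{KMS} for rational polygons and in \cite{OA} for irrational triangles. Its proof combines the Guillemin--Kazhdan identity \cite{GK}, applied to flat surfaces in \cite{FM}, with smoothing away from the corners. To our knowledge this is also the scheme of \cite{OA}, and we claim no novelty for it.

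The article is organized as follows. Section~\ref{sec2} contains the definitions. Section~\ref{sec3} treats the directions that are scattered by collisions, and Section~\ref{sec4} treats billiards without curved walls. Section~\ref{sec5} introduces molecules and ends with the main theorem.

\section{Basic definitions}\label{sec2}

\subsection{Phase space}
Let $P\subset\R^\nu$, $\nu\ge2$, be a compact convex polytope with interior points. It contains $N\ge2$ balls of radius $r$ and masses $m_i>0$. Put $d=N\nu$ and give $\R^d$ the inner product $\la\xi,\zeta\ra=\sum m_i\,\xi_i\cdot\zeta_i$. For a set $b$ of balls let
\[
L_b=\Big\{\xi:\ \xi_i=0\text{ for }i\notin b,\ \sum m_i\xi_i=0\Big\}.
\]
Let $P_r$ be the set of centres of balls of radius $r$ contained in $P$. The system is the billiard in
\[
Q=\{q\in P_r^N:\ |q_i-q_j|\ge2r\text{ for }i\ne j\}.
\]
A \emph{flat wall} is a hyperplane on which one ball touches the plane of a facet of $P$. A \emph{curved wall} $|q_i-q_j|=2r$ is a cylinder $W=\{|pq|=r_W\}$, where $p$ is the orthogonal projection onto $L_{\{i,j\}}$. We consider the flow $\Phi^t$ on $M=Q\times\{1/2<|v|<2\}$ with Lebesgue measure $\mu$. Functions on an energy surface are extended to be homogeneous of degree zero in $v$.

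\begin{definition}
The radius $r$ is \emph{non-critical} if at every point of $Q$ some vector has positive inner product with the inward normals of all walls through that point.
\end{definition}

\begin{lemma}\label{crit}
Only finitely many radii are critical. If $(2N-1)r$ is less than the inradius of $P$, then $r$ is non-critical and $Q$ is connected.
\end{lemma}

\begin{proof}
Consider the minimum of the functions $|q_i-q_j|/2$ and of the distances from the $q_i$ to the planes of the facets. A critical radius is the value of this minimum at a point where a convex combination of the gradients of the active functions vanishes. Such points form a semi-algebraic set. It is a finite union of connected manifolds with constant active set, and the minimum is constant on each of them.

Now let $o$ be the centre of a largest inscribed ball and let $r$ be as stated. In each cluster of touching balls choose a ball $k$, and give ball $i$ of that cluster the velocity $o+(1+\eps)(q_i-q_k)-q_i$. For small $\eps>0$ this opens all contacts. Thus no radius up to $r$ is critical. By \cite[Section 3]{BBK}, $Q$ is then a deformation retract of the configuration space for any smaller radius. Since configurations of $N$ distinct points form a connected space, $Q$ is connected.
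\end{proof}

From now on $r$ is non-critical. Then every component of $Q$ has connected interior. Two walls through a point of $Q$ are transversal, since their normals are neither equal nor opposite. The tangent cones of $Q$ contain balls of a fixed radius about unit vectors, so the billiard is non-degenerate in the sense of Burago, Ferleger and Kononenko. By their theorem \cite{BFK}, \emph{the number of collisions in a time interval of length one is uniformly bounded}.

\subsection{Collisions and Jacobi fields}
A collision is \emph{regular} if it is not tangential and takes place on one wall only. A tangency counts as a non-regular collision. Let $\n$ be the inward unit normal, $c=|\la v,\n\ra|$, and $\rho$ the distance from the collision point to the other walls. The collision map preserves $d\lambda=c\,d\sigma\,dv$, where $\sigma$ is area on $\partial Q$. By transversality $\sigma\{\rho\le\eps\}\le C\eps$, so
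\begin{equation}\label{int}
\int c^{-\alpha}\rho^{-\beta}\,d\lambda<\infty\qquad(\alpha<2,\ \beta<1).
\end{equation}
The two flights adjacent to a collision last between $\rho/2$ and $C$. We write $t_j$ for the collision times and $y_j$ for the collisions. For $\Psi\ge0$, the sum $\sum_{0<t_j\le\tau}\Psi(y_j)$ has $\mu$-integral $\tau\int\Psi\,d\lambda$.

Let $(\xi,\eta)$ be a variation of $(q,v)$ at fixed time. In flight $\dot\xi=\eta$ and $\dot\eta=0$. At a collision with reflection $R$,
\[
\xi^+=R\xi^-,\qquad \eta^+=R(\eta^-+K\xi^-).
\]
Here $K=0$ on a flat wall. On a curved wall, with $v$ the incoming velocity,
\[
K=\frac{2c}{r_W}S^*S,\qquad S\zeta=p\zeta+\frac{\la\zeta,\n\ra}{c}\,pv,\qquad \ker K=\{\zeta:\ p\zeta\parallel pv\}.
\]
The collision time and the normal vary by $\delta t=\la\xi,\n\ra/c$ and $\delta\n=S\xi/r_W$.

We use the reflections to identify the spaces $\R^d$ along an orbit. Then $\xi$ is continuous, $\dot\xi$ jumps by $K_j\xi$, and we call $\xi$ a \emph{Jacobi field}. The \emph{energy} of any path $\xi$ on a time interval $I$ is
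\[
\int_I|\dot\xi|^2dt+\sum_{t_j\in I}\la K_j\xi(t_j),\xi(t_j)\ra .
\]
For a Jacobi field it equals the increment of $\la\xi,\dot\xi\ra$, so $|\xi|^2$ is convex. The covectors transported by the flow are $(\xi,\eta)\mapsto\la w,\eta\ra-\la\dot w,\xi\ra$, where $w$ is a Jacobi field.

\subsection{Derivatives of bounded functions}
For a bounded function $f$ and a smooth vector field $e$, let $ef$ be the distribution $\varphi\mapsto-\int f\dv(\varphi e)\,d\mu$.

\begin{lemma}\label{bv}
Let $\Sigma=\{s=0\}$ be a smooth hypersurface, $ds\ne0$.
\begin{enumerate}
\item If $ef$ is supported in $\Sigma$, then it is a measure.
\item If $ef$ is a measure, its restriction to $\Sigma$ is locally bounded by $C|es|$ times area.
\item A measure $ef$ does not charge a semi-algebraic set of codimension at least two. If $ef$ vanishes outside a closed set of this kind, then $ef=0$.
\end{enumerate}
\end{lemma}

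\begin{proof}
For (1) and (2), multiply the test function by a bump function of $s/\eps$ and let $\eps\to0$. For (3), use cutoffs around the set whose gradients tend to zero in $L^1$.
\end{proof}

In particular, if $df$ restricted to a smooth subbundle is a measure, then on $\Sigma$ it is a multiple of the restriction of $ds$.

\section{Curved directions}\label{sec3}

In this section $f$ is a flow-invariant function on $M$ with $|f|\le1$.

\subsection{Windows}
Let $a\le0\le b$, where none of these three times is a collision time of $x_0$. The segment $\Phi^{[a,b]}x_0$ is a \emph{window} if it contains no tangency and no ball takes part in two collisions at the same moment. Simultaneous collisions of disjoint groups of balls are allowed. They commute, so the segment depends analytically and semi-algebraically on $x$ in a small ball about $x_0$. Its \emph{neutral space} is
\[
\N_0(x)=\bigcap_j\ker K_j\ni v .
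\]
The \emph{rank} $k\ge1$ of the window is the least dimension of $\N_0$ on this ball. It is attained outside a closed semi-algebraic set $J$ of codimension at least one. Outside $J$ we put
\[
\N=\N_0,\qquad \cH=\N^\perp\times\N^\perp .
\]

\begin{lemma}\label{neutral}
If $w\in\N_0(q,v)$ and $s$ is small, then
\[
\N_0(q+sw,v)=\N_0(q,v+sw)=\N_0(q,v).
\]
\end{lemma}

\begin{proof}
Both perturbations displace the orbit by multiples of $w$. At a curved wall $pw\parallel pv$, so the projected line is unchanged. By induction all reflections and the directions of all the vectors $pv$ are unchanged, and these determine $\N_0$.
\end{proof}

\begin{theorem}\label{curved}
For every window, $ef=0$ near $x_0$ for every smooth vector field $e$ with values in $\cH$ outside $J$.
\end{theorem}

The flow carries $\cH$ along the window, so it is enough to treat windows of the form $[0,\tau]$. We argue by induction on the rank. \emph{For the rest of the section we assume the theorem for all windows of rank less than $k$.}

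\subsection{A divergence estimate}
Let $x$ have no collision in $[-t_0,t_0]$, where $0<t_0\le1$. We \emph{truncate} its orbit: we retain finitely many consecutive regular collisions on each side of time $0$, and continue by straight lines beyond them. Fix $T_-<0<T_+$ at distance at least $1$ from $0$ and from the retained collisions. We also allow the \emph{one-sided} case, in which $T_-=0$ and no past collision is retained.

The Jacobi fields of the truncated orbit that vanish at $T_-$ satisfy $\eta=A\xi$. Those that vanish at $T_+$ satisfy $\eta=-B\xi$. The numbers $\la A(t)\zeta,\zeta\ra$ and $\la B(t)\zeta,\zeta\ra$ are the least energies of paths joining $\zeta$ at time $t$ to $0$ at time $T_-$ and $T_+$, respectively. With $G=(A+B)^{-1}$, the projection onto the first family along the second is
\[
\pi^u=\begin{pmatrix}GB&G\\AGB&AG\end{pmatrix}.
\]
In the one-sided case $\pi^u(\xi,\eta)=(0,\eta+B\xi)$ at time $0$.

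Given a smooth vector field $e$ near $x$, put $Z^u=\pi^ue$ and $Z^s=e-Z^u$. Let $\xi$ be the Jacobi field of $Z^s$ for $t>0$ and of $-Z^u$ for $t<0$. Let $E_j^2$ be its energy on the part of $[t_j-1,t_j+1]$ that lies on the same side of $0$ as $t_j$. Let $\N'$ be any subspace annihilated by all retained $K_j$, and let $g_j$ be the norm of $G(t_j)$ on its orthogonal complement.

\begin{lemma}\label{div}
There is a function $\Psi\in L^1(\lambda)$, bounded below by a positive constant, such that
\[
|\dv Z^u-\tr(\pi^uDe)|\le C\sum_j\Big[\big(|\xi(t_j)|+E_j\big)\Psi(y_j)+E_j\big(g_j\Psi(y_j)\big)^{1/2}\Big].
\]
The sum runs over the retained collisions, and $C$ depends only on $Q$ and $t_0$.
\end{lemma}

\begin{proof}
Let $\phi_s$ be the flow of $e$, let $q_\pm(x)$ be the positions of the truncated orbit at times $T_\pm$, and put $\mathcal P_s(x)=(q_-(x),q_+(\phi_sx))$. The derivative of $\mathcal P_0^{-1}\mathcal P_s$ at $s=0$ is $Z^u$. Therefore
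\[
\dv Z^u=\frac{d}{ds}\Big|_{s=0}\log|\det D\mathcal P_s(x-sZ^u)| .
\]
Along this family the past and the future of the orbit are displaced by $\xi$.

The truncated flow preserves volume, so $|\det D\mathcal P_s|=|\det Y|$. Here $Y$ is the block, taking velocity at $T_-$ to position at $T_+$, of an ordered product of $D\phi_s$ and of matrices
\[
\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
\begin{pmatrix}R&0\\0&R\end{pmatrix},\qquad
\begin{pmatrix}1&0\\K&1\end{pmatrix}.
\]
Inserting a factor $1+sX$ at some place changes $\log|\det Y|$, to first order, by $s\tr(\pi^uX)$, with $\pi^u$ evaluated at that place. The factor $D\phi_s$ contributes $\tr(\pi^uDe)$. A flight contributes the variation of its duration times the trace of $AGB=(A^{-1}+B^{-1})^{-1}$, and this matrix is constant during the flight. At a collision $A^+=A^-+K$ and $B^-=B^++K$, while $G$ is continuous. Summing by parts, we find that flat walls contribute nothing and that each curved collision contributes
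\begin{equation}\label{three}
\delta t\,\tr(A^-GK-KGB^+)+\tr\big((GB^+-B^+G)R\,\delta R\big)+\tr(G\,\delta K).
\end{equation}
On $\N'$ the operators $A,B,G$ are scalar, and $\la\delta K\,w,w\ra=0$ for $w\in\N'$. So in the last two traces we may restrict $G$ to the complement of $\N'$, where its norm is $g=g_j$.

Put
\[
b=1+\sum_{|t_i-t_j|\le1}c_i^{-1},\qquad a=\min(\rho^{-1},b),\qquad \Psi=c^{-3/2}+a/c .
\]
By the collision bound and \eqref{int}, $b\in L^{3/2}(\lambda)$. Since $a/c\le c^{-1}\rho^{-1/2}b^{1/2}$, H\"older's inequality with exponents $3/2$ and $3$ gives $\Psi\in L^1(\lambda)$. With $E=E_j$ we have
\begin{gather*}
\|K\|^{1/2}\le C|pv|c^{-1/2},\qquad |S\xi|\le Cc^{-1/2}E,\\
\|A^-\|+\|B^+\|\le Ca,\qquad |\eta^\pm|\le Ca^{1/2}E .
\end{gather*}
The first line follows from the definition of $K$. For the bound on $A^-$ and $B^+$, test with a path that falls linearly to zero, either within the adjacent flight or within time $t_0$. For $\eta^\pm$, use either the energy of the adjacent flight, or the mean of $\eta$ over a unit interval together with its jumps, which are at most $Cc_i^{-1/2}E$.

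Each of $K,A^-,B^+$ is at most $G^{-1}$. Also $|\delta t||pv|\le|\xi|+|S\xi|$. Hence the first term of \eqref{three} is at most
\[
C|\delta t|\,\|K\|^{1/2}a^{1/2}\le C(|\xi|+c^{-1/2}E)(a/c)^{1/2}.
\]
The second is at most $C(ga)^{1/2}|\delta\n|\le CE(ga/c)^{1/2}$. For the third, differentiation gives $|\delta c|\le|\eta^-|+2|\delta\n|$ and
\begin{gather*}
\delta K=\frac{\delta c}{c}K+\frac{2c}{r_W}(\delta S^*S+S^*\delta S),\\
\delta S\,\zeta=\frac{\la S\zeta,\delta\n\ra}{c}\,pv+\frac{\la\zeta,\n\ra}{c}\,S\eta^- .
\end{gather*}
Compute the trace on the columns $\zeta$ of the square root of the restricted $G$. They satisfy $|\zeta|\le g^{1/2}$ and $\la K\zeta,\zeta\ra\le1$, so $|S\zeta|\le Cc^{-1/2}$. Moreover $c^{-1}|\la\zeta,\n\ra||pv|\le|\zeta|+|S\zeta|$ and $|S\eta^-|\le2|pv||\eta^-|/c$. The third term is therefore at most
\[
C\Big[\frac{|\eta^-|+|\delta\n|}{c}+\Big(\frac gc\Big)^{1/2}|\eta^-|\Big]
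\le CE\Big[c^{-3/2}+\frac{a^{1/2}}{c}+\Big(\frac{ga}{c}\Big)^{1/2}\Big].
\]
These three bounds prove the lemma.
\end{proof}

\subsection{Cutoffs and absorption}
Let $U$ be a small ball of initial points of our window $[0,\tau]$, with no collision in $[-t_0,t_0]$. Assume that $\N$ is, or extends to, an analytic bundle on a neighbourhood of $\overline U$. Constants may now depend on $U$. We write
\[
x_l=\Phi^{l\tau}x,\qquad \overline\Psi(x)=1+\sum_{0<t_j\le\tau}\Psi(y_j)\in L^1(\mu).
\]

Follow the orbit of $x\in U$, forward or backward, as long as its collisions are regular. Call a collision \emph{absorbing} if $K_j\N$ does not vanish identically near $x$. By analyticity this property is locally constant in $x$. Prolonging the window past an absorbing collision lowers its rank. The induction hypothesis therefore gives:
\begin{equation}\label{abs}
\begin{gathered}
\text{if the orbit of $x$ reaches an absorbing collision, then}\\
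\text{$ef=0$ near $x$ for every section $e$ of $\cH$.}
\end{gathered}
\end{equation}

Next we cut off the singularities among the first $n$ future collisions. Let $s_j$ be the least of three numbers: $\rho_j$, $c_j$, and the distance from the flight arriving at $y_j$ (its part after time $0$) to the walls that it does not touch. Fix a smooth $\vartheta:\R\to[0,1]$ equal to $0$ below $1/2$ and to $1$ above $1$. Put
\[
\chi=\vartheta\big(\eps^{-1}\min_{j\le n}s_j\big),
\]
and put $\chi=0$ if one of these collisions is not regular. This function is Lipschitz. It vanishes near the singular orbits and tends to $1$ elsewhere as $\eps\to0$. The same is true if we stop the minimum at the first absorbing collision, inclusive.

Suppose the Jacobi field of a vector $Z$ has size at most $h_j$ and energy at most $h_j^2$ on the $j$-th flight. Then
\[
|Z\rho_j|\le Ch_j/c_j,\qquad |Zc_j|\le Ch_j(\rho_j^{-1/2}+c_j^{-1}).
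\]
The third number matters only when it is attained at an interior point of the flight, near a curved wall, and then its derivative is at most $h_j$. Let $O_\eps$ be the set of collisions whose arriving flight has such a closest approach at distance at most $\eps$. For each velocity, the corresponding lines have cross-section $O(\eps)$, so $\lambda(O_\eps)\le C\eps$. We obtain
\begin{equation}\label{cut}
|Z\chi|\le C\sum_jh_j\Gamma_\eps(y_j),\qquad \sup_\eps\int\Gamma_\eps\,d\lambda<\infty,
\end{equation}
where
\[
\Gamma_\eps=\eps^{-1}\big[c^{-1}1_{\rho\le\eps}+(\rho^{-1/2}+c^{-1})1_{c\le\eps}+1_{O_\eps}\big].
\]
Cutoffs for the past are defined by reversing time.

\subsection{Bounded variation}

\begin{proposition}\label{finite}
If $\overline U\cap J=\emptyset$, then $ef$ is a finite measure on $U$ for every section $e$ of $\cH$ that is smooth on $\overline U$.
\end{proposition}

\begin{proof}
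Fix a large $n$. On each side of time $0$ retain the first $n$ collisions or, if one of them is absorbing, those before the first absorbing one. Take $T_\pm=\pm T$, where the constant $T$ exceeds the duration of any $n$ flights by $\tau+1$. This gives a splitting $e=Z^s+Z^u$ almost everywhere. Both parts lie in $\cH$, because $A$ and $B$ preserve $\N$ and $\N^\perp$. All constants below are independent of $n$.

\emph{Step 1: decay.} Since $\overline U$ misses $J$, every path $\zeta:[0,\tau]\to\N^\perp$ over a point of $U$ satisfies
\begin{equation}\label{poinc}
\sup|\zeta|^2\le C\cdot\text{(energy of $\zeta$ on $[0,\tau]$)}.
\end{equation}
Hence $G\le C$ on $\N^\perp$ at time $0$. Also $A,B\le C$ at points of $U$. So $Z^s$, $Z^u$ and the energy of $\xi$ are bounded.

Call $[l\tau,(l+1)\tau]$ the $l$-th block, and call it a \emph{visit} if $x_l\in U$. Let $\kappa(l)$ be the number of visits strictly between $0$ and $l$. If all collisions of a visit are retained, the transported space $\N(x)$ is contained in $\N(x_l)$, and so equals it. The energy of $\xi$ beyond this block, away from time $0$, is at most $C|\xi(l\tau)|^2$. By \eqref{poinc} this is at most $C$ times the energy in the block. Thus the remaining energy drops by a fixed factor at every visit. Moreover $|\xi|$ decreases away from time $0$.

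Consequently there is $\theta<1$ with the following property. If block $l$ contains a retained collision or the first absorbing one, then
\[
|\xi|^2+\text{(remaining energy)}\le C\theta^{2\kappa(l)}
\]
from the start of this block outward. Up to a change of $C$, this also holds a bounded time further inward. The variational description of $G^{-1}$ and \eqref{poinc} show that $g_j$, taken with $\N'=\N$, is at most $C$ times one plus the time from $t_j$ to the nearest visit in the direction of $0$.

For any function $u\ge0$ on $M$,
\begin{equation}\label{geo}
\int_U\sum_{l\in\mathbb Z}\theta^{\kappa(l)}u(x_l)\,d\mu\le C\int_Mu\,d\mu .
\end{equation}
Indeed, after the changes of variable $y=x_l$, the weights attached to a given $y$ form two geometric series.

\emph{Step 2: the divergence.} Consider a maximal stretch of $m$ consecutive blocks, on one side of $0$, with the same value of $\kappa$. There $g_j\le Cm$, and $\sum E_j^2\le C\theta^{2\kappa}$ by the collision bound. The Cauchy--Schwarz inequality gives
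\[
\sum_jE_j(g_j\Psi(y_j))^{1/2}\le C\theta^\kappa\Big(m+\sum_j\Psi(y_j)\Big).
\]
The only unbounded entry of $\pi^u$ at time $0$ is $G=T/2$ on $\N$. Its contribution to $\tr(\pi^uDe)$ is a multiple of $\sum\la w,\partial_we_v\ra$. Here $w$ runs over an orthonormal basis of $\N$, $\partial_w$ acts on $q$, and $e_v\in\N^\perp$ is the velocity part of $e$. This sum vanishes by Lemma~\ref{neutral}. Lemma~\ref{div} now yields
\begin{equation}\label{dom}
|\dv Z^s|+|\dv Z^u|\le C\sum_l\theta^{\kappa(l)}\overline\Psi(x_l).
\end{equation}
The right side is independent of $n$, and it is integrable by \eqref{geo}.

Let $\chi^\pm$ be the future and past cutoffs, stopped at absorption, with parameters $\eps_\pm$. By \eqref{cut} and \eqref{geo},
\begin{equation}\label{flux}
\int_U\big(|Z^s\chi^+|+|Z^u\chi^-|\big)\,d\mu\le C .
\end{equation}

\emph{Step 3: integration by parts.} Let $\varphi\in C_c^\infty(U)$ with $|\varphi|\le1$. Almost everywhere
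\[
\dv(\varphi e)=\dv(\varphi Z^s)+\dv(\varphi Z^u).
\]
Choose a smooth function $\psi$ of the post-collision state, with $|\psi|\le1$, compactly supported among the regular collisions and close to $f$ in $L^1(\lambda)$. Let $f_n=f$ where one of the first $n$ future collisions is absorbing, and let $f_n=\psi(y_n)$ elsewhere. By invariance,
\[
\|f-f_n\|_{L^1(U)}\le C\|f-\psi\|_{L^1(\lambda)}.
\]
In view of \eqref{dom}, we can choose $\psi$ so that $|\int(f-f_n)\dv(\varphi Z^s)|\le1$ for all $n$.

The field $\widetilde Z=e-\chi^-Z^u$ is a Lipschitz section of $\cH$ near the support of $\chi^+$. By \eqref{abs}, the derivatives of $f_n\chi^+$ along $\cH$ are bounded functions. Hence
\[
\int f_n\chi^+\dv(\varphi\widetilde Z)=-\int\varphi\,\widetilde Z(f_n\chi^+).
\]
Let $\eps_-\to0$ and then $\eps_+\to0$. Using \eqref{flux} we get
\[
\Big|\int f_n\dv(\varphi Z^s)\Big|\le C+\int_U|Z^sf_n| .
\]
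Where absorption has occurred, $Z^sf_n=0$ by \eqref{abs}. Elsewhere $|Z^sf_n|\le C_\psi|\xi(t_n)|$, because $|\eta|\le|\xi|$ just after the last retained collision. By Step~1 and Poincar\'e recurrence, the last integral tends to zero as $n\to\infty$.

The term with $Z^u$ is treated in the same way, approximating $f$ by a function of the past. Thus $|\int f\dv(\varphi e)|\le C$, with $C$ independent of $\varphi$.
\end{proof}

\subsection{Recurrence}
The ball $U$ may now meet $J$, provided that $\N$ extends analytically.

\begin{proposition}\label{zero}
Suppose that on $U$
\[
ef=\big(\la w,\eta\ra-\la\dot w,\xi\ra\big)\,\omega\qquad\text{for all sections }e=(\xi,\eta)\text{ of }\cH,
\]
where $\omega$ is a finite positive measure and $w,\dot w$ are Borel sections of $\N^\perp$ with $|w|^2+|\dot w|^2=1$. Suppose also that $w\perp\N_0(x)$ for $\omega$-almost every $x$. Then $\omega=0$.
\end{proposition}

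\begin{proof}
Let $w(t)$ be the Jacobi field with initial data $(w,\dot w)$. Put $E^+=\{\la w,\dot w\ra\ge0\}$. We prove that $\omega(E^+)=0$.

\emph{Step 1: almost every point of $E^+$ has a regular future without absorbing collisions.} Points that reach an absorbing collision have no mass, by \eqref{abs}. Consider the points that first meet a non-regular collision, at a time $t^*>0$. Apart from sets of codimension at least two, they lie on countably many hypersurfaces. Each of these is defined by the condition that a flight is tangent to a cylinder or meets the intersection of two walls. Its conormal annihilates the variations with $\xi(t^*)=0$, so the Jacobi field of the conormal vanishes at $t^*$. So does the component of that field in $\N^\perp$. By Lemma~\ref{bv}, $w(t^*)=0$ at $\omega$-almost all these points. Convexity then gives $\la w,\dot w\ra<0$, so they are not in $E^+$.

\emph{Step 2: almost every point of $E^+$ returns to $U$.} Otherwise there is a compact set $E_0\subset E^+$ of positive measure whose points are as in Step~1 and satisfy $x_l\notin U$ for all $l\ge1$. Take $\beta\in C_c^\infty(U)$ with $0\le\beta\le1$, equal to $1$ on an open set $U_1\supset E_0$. Let $h$ be a smooth section of $\N^\perp$ with compact support in $U_1$.

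Use the one-sided truncation with $n$ collisions, and let $Z=(h,-Bh)$ be the part $Z^s$ of $(h,0)$. Put
\[
\gamma=\prod_{0<l\tau<t_n}\big(1-\beta(x_l)\big)
\]
if none of the first $n$ collisions is absorbing, and $\gamma=0$ otherwise. Then $\chi\gamma Z$ is a Lipschitz section of $\cH$, and
\begin{equation}\label{gauss}
\begin{split}
\int\chi\gamma\,\la\dot w+Bw,h\ra\,d\omega&=\int f\dv(\chi\gamma Z)\,d\mu\\
&\le\int\big(\gamma|\dv Z|+|Z\gamma|\big)\,d\mu+\int\gamma|Z\chi|\,d\mu .
\end{split}
\end{equation}

Let $l_1(x)$ be the first $l\ge1$ with $x_l\in U_1$. Both $\gamma$ and $Z\gamma$ vanish unless $t_n\le l_1\tau$. The Jacobi field of $Z$ has size at most $|h|$ and energy at most $C|h|^2$, and $\|G(t)\|\le t$. Lemma~\ref{div} with $\N'=0$ and the Cauchy--Schwarz inequality give
\[
\gamma|\dv Z|+|Z\gamma|\le C_h\,1_{\{t_n\le l_1\tau\}}\sum_{0\le l<l_1}\overline\Psi(x_l).
\]
The sum is integrable over $U_1$, because the first-return tower over $U_1$ embeds in $M$. So the first integral in the last line of \eqref{gauss} tends to zero as $n\to\infty$.

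By \eqref{cut}, the second integral is at most $C\sum_{j\le n}\int|h|\,d\mu_{j,\eps}$, where
\[
\mu_{j,\eps}=1_{\{t_j\le l_1\tau\}}\Gamma_\eps(y_j)\,\mu|_{U_1}.
\]
The same tower shows that the total mass of $\sum_j\mu_{j,\eps}$ is at most $C$. Along a sequence $\eps\to0$, each $\mu_{j,\eps}$ converges weakly to a measure $\mu_j$. This limit is carried by points whose first $j$ collisions are not all regular. Hence $\mu_*=\sum_j\mu_j$ is finite, is independent of $h$ and $n$, and satisfies $\mu_*(E_0)=0$.

On $E_0$ we have $\gamma=1$ and $\chi\to1$. Put $h_0=w$ where $w\ne0$, and $h_0=\dot w$ elsewhere. On $E_0$, the quantity $\la\dot w+Bw,h_0\ra$ is bounded below by a positive function independent of $n$. Indeed, if $w\neq0$ then $\la Bw,w\ra$ is at least the least energy on $[0,\tau]$ of a path starting at $w$, and this is positive because $w\notin\N_0$.

In \eqref{gauss} let $\eps\to0$, then $n\to\infty$, and then let $h$ tend to $h_01_{E_0}$ in $L^1(\omega+\mu_*)$. The right side tends to zero. Since $B\le C$, the left side stays above a positive constant. This is a contradiction.

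\emph{Step 3: growth.} For almost every $x\in E^+$ let $x_l$ be the first return to $U$. Near $x$, the map $\Phi^{l\tau}$ is a diffeomorphism preserving $\mu$ and $f$. It maps $\cH$ onto $\cH$, because no collision up to the end of the window at $x_l$ is absorbing. So it transports the covector-valued measure $(w,\dot w)\,\omega$ according to the Jacobi equation. The first-return map is injective, and by convexity it maps $E^+$ into itself. Therefore
\[
\int_{E^+}|w(l\tau)|\,d\omega\le\int_{E^+}|w(0)|\,d\omega<\infty .
\]
But $w$ has positive energy on $[0,\tau]$, so $|w(l\tau)|>|w(0)|$ almost everywhere on $E^+$. Hence $\omega(E^+)=0$.

The set $\{\la w,\dot w\ra<0\}$ is treated by the same three steps with time reversed. There the strict inequality supplies both the positivity in Step~2 and the growth in Step~3.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{curved}]
Outside $J$, the theorem follows from Propositions~\ref{finite} and~\ref{zero}.

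The entries of the orthogonal projection onto $\N$ are bounded quotients of analytic functions. Outside a closed semi-algebraic set $J'$ of codimension at least two, $J$ is an analytic hypersurface along which the denominators vanish to constant order. There a bounded quotient is analytic, so $\N$ extends across $J$.

Near a point of $J\setminus J'$, the derivatives of $f$ along $\cH$ are supported in $J$. By Lemma~\ref{bv} they form a finite measure, proportional to the restriction of the conormal of $J$. By Lemma~\ref{neutral}, the vectors $(0,w')$ with $w'\in\N_0(x)$ are tangent to $J$. Hence $w\perp\N_0(x)$, and Proposition~\ref{zero} applies. Finally, Lemma~\ref{bv}(3) removes $J'$.
\end{proof}

\section{Flat directions}\label{sec4}

\begin{theorem}\label{flat}
Let $\Pi$ be a compact convex polytope in a Euclidean space of dimension at least two. Every bounded measurable function invariant under the billiard flow in $\Pi$ is almost everywhere independent of the position.
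\end{theorem}

Glue two copies of $\Pi$ along their open facets. The result is a flat manifold, from which only the faces of codimension at least two are missing. We call their union the skeleton. Invariant functions lift to the tangent bundle of this manifold, which we equip with volume times the Gaussian measure in $v$. Let $\nabla$ be the derivative in $q$ and $X=v\cdot\nabla$. Let $u_k$ be the component of $u$ in the Hermite polynomials of degree $k$ in $v$.

\begin{lemma}\label{pestov}
There are constants $c_k>0$ with the following property. If $u$ has compact support in $q$ and $u,\nabla u,Xu,\nabla Xu\in L^2$, then
\[
\sum_{k\ge0}c_k\|\nabla u_k\|^2\le2\|u\|\,\|\nabla Xu\| .
\]
\end{lemma}

\begin{proof}
In local Euclidean coordinates put $a_i=\partial_{v_i}$ and $a_i^*=v_i-\partial_{v_i}$. Then $X=X_++X_-$, where $X_+=\sum a_i^*\partial_{q_i}$ and $X_-=\sum a_i\partial_{q_i}$ are globally defined and $X_+^*=-X_-$. The relation $[a_i,a_j^*]=\delta_{ij}$ and integration by parts in $q$ give
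\begin{gather*}
\|X_+u_k\|^2=\|X_-u_k\|^2+\|\nabla u_k\|^2,\\
\|X_-u_k\|^2=\sum_{i,j}\la a_j\partial_{q_i}u_k,a_i\partial_{q_j}u_k\ra\le k\|\nabla u_k\|^2 .
\end{gather*}
With $s_k=(k+1)^{-1/2}$ consider
\begin{multline*}
\sum_{k=1}^ms_k\la(Xu)_k,X_+u_{k-1}-X_-u_{k+1}\ra\\
=\sum_{k=1}^ms_k\big(\|X_+u_{k-1}\|^2-\|X_-u_{k+1}\|^2\big).
\end{multline*}
Moving $X_\pm$ onto $(Xu)_k$ bounds the left side by $2\|u\|\|\nabla Xu\|$. The right side is at least
\[
\sum_{k<m}c_k\|\nabla u_k\|^2-C\sqrt m\,\big(\|\nabla u_m\|^2+\|\nabla u_{m+1}\|^2\big),
\]
where $c_k=(k+1)(k+2)^{-1/2}-k^{1/2}>0$. Since $\sum\|\nabla u_k\|^2<\infty$, the last term tends to zero along a subsequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{flat}]
We may assume that the function $f$ is real, that $|f|\le1$, and that $f$ vanishes unless $1/2<|v|<2$. Fix a small $\gamma>0$ and put $T=\gamma/\eps$.

Let $D(x)$ be the least distance to the skeleton along the orbit of $x$ for $|t|\le2T$. Parallel orbits stay parallel while they are closer to each other than to the skeleton, so $D$ is $1$-Lipschitz in $q$. Let $\beta$ be a smooth probability density supported in $(-1,1)$, and put
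\[
h=\int\beta(t)\,\vartheta\big(D\circ\Phi^{Tt}/4\eps\big)\,dt .
\]
Then $h$ vanishes within $2\eps$ of the skeleton, and
\[
|\nabla h|\le C/\eps,\qquad |Xh|\le C/T,\qquad |\nabla Xh|\le C/(T\eps).
\]
An orbit that comes within $4\eps$ of the skeleton spends time at least $\eps/2$ in its $5\eps$-neighbourhood, which has volume $O(\eps^2)$. So $\{h\ne1\}$ has measure at most $CT\eps=C\gamma$.

Let $f^\eps$ be the convolution of $f$ in $q$ with a radial mollifier of radius $\eps$. On the support of $h$ we have $Xf^\eps=0$ and $|\nabla f^\eps|\le C/\eps$. Thus $u^\eps=hf^\eps$ satisfies
\[
|Xu^\eps|\le C/T,\qquad |\nabla Xu^\eps|\le C/\gamma,\qquad \|u^\eps-f\|\le C\sqrt\gamma+o(1).
\]
As $\eps\to0$, it follows that $\nabla Xu^\eps\to0$ weakly in $L^2$. Along a subsequence, $u^\eps$ tends weakly to some $u$ with $\|u-f\|\le C\sqrt\gamma$. By Mazur's lemma, both limits are strong for suitable convex combinations. Lemma~\ref{pestov}, applied to these combinations, gives $\nabla u_k=0$ for every $k$. Letting $\gamma\to0$ gives $\nabla f=0$.
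\end{proof}

\section{Molecules}\label{sec5}

\subsection{Fusing two molecules}
Let $L\subset\R^d$ be a subspace with $\dim L\ge2$. A function on an open set of states is \emph{$L$-free} if it is annihilated by the fields $(\xi,0)$, $\xi\in L$, and $(0,\Omega v)$, $\Omega\in\mathfrak{so}(L)$. Locally it then depends only on the components of $q$ and $v$ in $L^\perp$ and on the length of the component of $v$ in $L$.

For solutions of $v\cdot\nabla_qF=0$, freeness propagates along straight lines. If $L_1$ and $L_2$ are not orthogonal, then $SO(L_1)$ and $SO(L_2)$ generate a group transitive on the spheres of $L_1+L_2$ \cite[Section 3]{SSz}. Taking commutators of vector fields, we get:
\begin{equation}\label{sum}
\begin{gathered}
\text{if $L_1\not\perp L_2$, a function that is $L_1$-free and $L_2$-free}\\
\text{is $(L_1+L_2)$-free.}
\end{gathered}
\end{equation}

A \emph{molecular system} is a partition of the balls into \emph{molecules}, each given a rigid shape in which its balls do not overlap and are connected by contacts. Molecules move by translation only. We require the shapes to be \emph{generic}: no difference $q_i-q_j$, $i\ne j$, within a molecule is parallel or orthogonal to a facet normal of $P$, or equals such a difference within another molecule. This ensures that different contacts define different walls.

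The positions form an affine space parallel to $L^\perp$, where now $L=\bigoplus_bL_b$ is the sum over the molecules. The condition that all molecules lie in $P$ defines a convex polytope $\Pi$ in this space. Let $\cQ\subset\Pi$ be a connected component of the open set where the molecules are disjoint from each other and from $\partial P$. We keep the full velocity $v\in\R^d$. Its component in $L$ is a passive parameter of the billiard in $\cQ$, and functions are regarded as constant along $L$ in $q$.

To a contact $W$ between molecules $a$ and $b$ we attach the space $L_W=L_{a\cup b}$. To a contact of a molecule $a$ with a facet, whose wall has normal $\n$, we attach $L_W=L_a+\R\n$. A contact is \emph{active} unless it is the contact of a one-ball molecule with a facet. A boundary point is \emph{simple} if no molecule takes part in two contacts there.

\begin{definition}
A bounded measurable function $F$ on $\cQ\times\R^d$, homogeneous of degree zero in $v$, is \emph{admissible} if the following hold.
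\begin{enumerate}
\item[(a)] It is invariant under the billiard flow in $\cQ$, and it is $L_b$-free for every molecule $b$ with more than one ball.
\item[(b)] Let $q^*$ be simple and let $v^*$ be strictly incoming for all its contacts. Then, for small $t>0$, $F$ is $L_W$-free near $(q^*-tv^*,v^*)$ for every active contact $W$ at $q^*$.
\end{enumerate}
\end{definition}

The normal of $W$ lies in $L_W$, so the freeness in (b) persists after the collision.

\begin{lemma}\label{start}
Every bounded invariant function of the hard ball system is admissible for the partition into single balls.
\end{lemma}

\begin{proof}
The short segment through $(q^*,v^*)$ is a window. For a contact $W$ of two balls and $\Omega\in\mathfrak{so}(L_W)$, the vector $\Omega v$ is orthogonal to $\ker K$. By Theorem~\ref{curved}, the fields $(\Omega v,0)$ and $(0,\Omega v)$ annihilate the function. So does their commutator $(\Omega^2v,0)$. As $\Omega$ varies, the vectors $\Omega v$ and $\Omega^2v$ span $L_W$.
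\end{proof}

\begin{lemma}\label{fuse}
Let $F$ be admissible. Let $q^0\in\partial\cQ$ have a single contact $W_1$, between molecules $a$ and $b$, and let $p$ be the projection onto $L_1=L_{a\cup b}$.
\begin{enumerate}
\item Near $q^0$, the trace of $F$ on $W_1$ is a function of $q-pq$, $v-pv$ and $|pv|$.
\item Fuse $a$ and $b$ in their position at $q^0$, and suppose that the resulting shapes are generic. Then the trace defines an admissible function $F'$ on the component $\cQ'$ of the new system that contains $q^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (b), statement (1) holds locally for incoming velocities. The incoming directions of $pv$ form a connected hemisphere, and the reflection law gives the other hemisphere. This proves (1), at every point of $\cQ'$. Since the trace is locally independent of the relative position of $a$ and $b$, the function $F'$ is well defined. It is $L_1$-free, inherits the freeness for the other molecules, and satisfies $v\cdot\nabla_qF'=0$. It remains to verify (b) for $F'$, and the reflection law at almost every point of $\partial\cQ'$.

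Let $q^*$ be a simple point of $\partial\cQ'$. Call its contacts that do not involve $a\cup b$ \emph{spectators}. Near $q^*$, the molecules in spectator contacts move independently of the others. Describe them by their incoming straight lines, extended past the collision. In these coordinates the spectator walls disappear. By (b), $F$ keeps its freeness at the remaining walls, whatever the timing of the spectator collisions. Again by (b), freeness for an active spectator contact holds along almost every local trajectory of the other molecules, so it passes to the trace.

If $a\cup b$ has no contact at $q^*$, this proves both (b) and the reflection law. Otherwise there is exactly one further wall $W_2$, and we may assume that it involves $a$. Let $\n_1\in L_1$ and $\n_2$ be the inward normals of the two walls in the old system. Write
\[
\n_2=\n_2'+\n_2'',\qquad \n_2'\in L_1,\quad \n_2''\perp L_1,\qquad \beta=\la v,\n_2''\ra .
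\]
The normal of $W_2$ in the new system is proportional to $\n_2''\neq0$. Let $L'$ be the space attached to $W_2$ in the new system.

\emph{Case 1: $W_2$ is active in the old system.} Its old space $L_2$ is not orthogonal to $L_1$, and $L'=L_1+L_2$. Suppose that some $u\in L_1$ with $|u|=|pv|$ satisfies
\begin{equation}\label{sign}
\la u,\n_1\ra\big(\la u,\n_2'\ra+\beta\big)<0 .
\end{equation}
Replace $pv$ by $u$, which does not change $F'$. For $q\in W_1$ close to $q^*$, the line through $q$ with this velocity leaves $W_1$ in one direction of time and soon reaches $W_2$. It cannot return to $W_1$, by convexity. Along this segment $F$ is both $L_1$-free and $L_2$-free, hence $L'$-free by \eqref{sum}. Thus $F'$ is $L'$-free near $(q,v)$.

Let $\beta\ne0$ and $pv\ne0$. Since $\dim L_1\ge2$, we can take $u$ almost orthogonal to $\n_1$, with
\[
\beta\la u,\n_1\ra<0,\qquad \beta\la u,\n_2'\ra\ge-\beta^2/2 .
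\]
Making this choice with the normal of $W_1$ at $q$, we see that the required closeness of $q$ to $q^*$ is locally uniform in $v$, even as $pv\to0$. The set $\{pv=0\}$ is removable by Lemma~\ref{bv}(3). This proves (b).

For $\beta=0$, inequality \eqref{sign} can be solved if $\n_2'$ is not parallel to $\n_1$, that is, if the two contact directions in $\R^\nu$ are not parallel. This holds for almost every $q^*$; when $W_2$ is flat, it holds by genericity. For such $q^*$, the function $F'$ is $L'$-free near $(q^*,v)$, within $\cQ'$, for every $v$ with $pv\neq0$. A rotation in the plane of $\n_2''$ and $pv$ changes $\beta$ to $-\beta$ while keeping $pv\ne0$. This gives the reflection law.

\emph{Case 2: $a$ is a single ball touching a facet.} The ball of $b$ that touches $a$ has the same radius and does not touch this facet. Its centre is therefore farther from the facet, so $\la\n_1,\n_2\ra<0$. Extend $F$ by the reflection $R$ across the flat wall $W_2$. Because the corner is acute, the extended domain is the wedge between $W_1$ and its mirror image.

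The mirror image has the free space $RL_1$, which is not orthogonal to $L_1$, and $L_1+RL_1=L'$. Its normal is
\[
\n_1-2\la\n_1,\n_2\ra\n_2 .
\]
The component of this vector orthogonal to $L_1$ is a positive multiple of $\n_2''$. Its component in $L_1$ is parallel to $\n_1$ only if $\n_2'$ is. So the argument of Case~1 applies, with the mirror image in place of $W_2$.
\end{proof}

\subsection{Applications of fusing}
The hypotheses of the main theorem enter through the next lemma.

\begin{lemma}\label{overlap}
Suppose that $\nu=2$, or that $(2N-1)r$ is less than the inradius of $P$. Then any two molecules of a molecular system can be translated within $P$ so that they overlap.
\end{lemma}

\begin{proof}
Under the second hypothesis, each molecule can be placed with one of its balls at the centre of an inscribed ball of $P$.

Let $\nu=2$. For a molecule $a$, join the centres of its touching discs by segments. Let $S_a\subset P_r$ be the union of all translates of this graph that lie in $P_r$. This set is compact and path connected. The allowed translations form a bounded polygon. Hence $S_a$ touches supporting lines of $P_r$ whose outer normals lie in no closed half-circle.

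If $S_a$ and $S_b$ were disjoint, they would meet $\partial P_r$ within two disjoint closed arcs. The outer normals along these arcs fill two arcs of the unit circle with disjoint interiors. One of them has length at most $\pi$, a contradiction. So the two graphs can be made to meet. Then two centres, one from each molecule, are at distance less than $2r$.
\end{proof}

\begin{proposition}\label{const}
Under the hypothesis of Lemma~\ref{overlap}, every admissible function of every molecular system is constant almost everywhere.
\end{proposition}

\begin{proof}
We use induction on the number of molecules. If there is one, then $\cQ$ is the interior of $\Pi$, and Theorem~\ref{flat} shows that $F$ depends on $v$ only. By (b) and the reflection law, $F$ is $(L+\R\n)$-free for every facet normal $\n$ of $\Pi$. These normals span $L^\perp$. By \eqref{sum} and homogeneity, $F$ is constant.

Suppose there are at least two molecules. Call a point of $\partial\cQ$ \emph{good} if it has exactly one contact and this contact joins two molecules. Almost every contact direction gives generic shapes after fusing. So Lemma~\ref{fuse} and the induction hypothesis show that, near each good point, the trace of $F$ is a constant independent of $q$ and $v$. We show that all these constants agree.

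Let $O$ be the set of interior points of $\Pi$ at which two molecules touch or overlap. It is non-empty by Lemma~\ref{overlap}. Let $\phi$ be a smooth function on the interior of $\Pi$, with positive definite Hessian, that tends to infinity at $\partial\Pi$. For $x\in\cQ$ consider the points that minimize
\[
y\mapsto\phi(y)-\la\nabla\phi(x),y\ra
\]
on $O$. They lie on the boundary of a smooth strictly convex neighbourhood of $x$ whose interior is contained in $\cQ$. Every wall through such a point is tangent to this neighbourhood. Different curved walls never have the same normal at a common point: for the same pair of molecules they would be coinciding spheres, which genericity excludes. So the minimizers are good points.

Two minimizers are joined by a chord in $\cQ$ that is transversal at both ends. Nearby chords are billiard flights, so the two constants agree. The common constant is locally constant in $x$, because minimizers for nearby points accumulate only at minimizers for $x$. It is therefore constant on the connected set $\cQ$. Every good point is a minimizer for some nearby $x$. Hence the trace of $F$ has one value at all good points.

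Finally, consider the billiard in $\Pi$, in which molecules pass through each other. The states whose orbits never meet $O$ form an invariant set. By Theorem~\ref{flat}, its indicator is independent of $q$. This indicator vanishes over $O$, which has interior points, so the set has measure zero. Thus almost every orbit in $\cQ$ reaches a good point in the past or in the future, and $F$ is constant.
\end{proof}

\begin{theorem}\label{main}
Consider $N\ge2$ elastic hard balls of radius $r$ and arbitrary positive masses in a compact convex polytope $P\subset\R^\nu$, $\nu\ge2$, at a fixed positive energy.
\begin{enumerate}
\item If $\nu=2$, then for every non-critical $r$, and thus for all but finitely many $r$, the flow is ergodic on each connected component of the energy surface.
\item If $\nu$ is arbitrary and $(2N-1)r$ is less than the inradius of $P$, then the energy surface is connected and the flow is ergodic.
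\end{enumerate}
\end{theorem}

\begin{proof}
In both cases $r$ is non-critical; in case (2) this and the connectedness follow from Lemma~\ref{crit}. By Lemma~\ref{start}, a bounded invariant function is admissible on the interior of each component of $Q$. By Proposition~\ref{const}, it is constant there.
\end{proof}

\section{Further results and outlook}

\subsection{Hyperbolicity and mixing}
For windows of rank one, Theorem~\ref{curved} says that an invariant function on the energy surface is constant near every sufficient segment. This is the local ergodic theorem for our systems, with no Ansatz. The proof of Theorem~\ref{main} never needs such a segment to exist. By ergodicity, one sufficient segment in a component would make almost every point of that component sufficient, which is the usual starting point for the Bernoulli property.

\subsection{Dense gases in higher dimension}
Apart from Lemma~\ref{crit}, the bound on $r$ in Theorem~\ref{main}(2) is used only in Lemma~\ref{overlap}. The flow is therefore ergodic on each component for every non-critical radius at which the conclusion of that lemma holds. For $\nu\ge3$, two rigid molecules can be wedged in $P$ out of each other's reach. To go further one would have to let molecules change shape.

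\subsection{Other containers}
Convexity of $P$ and equality of the radii are both used in Section~\ref{sec5}. At critical radii the configuration space may have cusps, and our proof that $\Psi$ is integrable does not apply. We leave these cases, and non-convex polygons in particular, open.

\begin{thebibliography}{99}

\bibitem{BT} P. B\'alint and S. Troubetzkoy, \emph{Ergodicity of two hard balls in integrable polygons}, Nonlinearity 17 (2004), 2069--2090.

\bibitem{BBK} Y. Baryshnikov, P. Bubenik and M. Kahle, \emph{Min-type Morse theory for configuration spaces of hard spheres}, Int. Math. Res. Not. (2014); arXiv:1108.3061.

\bibitem{BLPS} L. Bunimovich, C. Liverani, A. Pellegrinotti and Yu. Suhov, \emph{Ergodic systems of $n$ balls in a billiard table}, Comm. Math. Phys. 146 (1992), 357--396.

\bibitem{BFK} D. Burago, S. Ferleger and A. Kononenko, \emph{Uniform estimates on the number of collisions in semi-dispersing billiards}, Ann. of Math. 147 (1998), 695--708.

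\bibitem{CS07} N. Chernov and N. Sim\'anyi, \emph{Flow-invariant hypersurfaces in semi-dispersing billiards}, Ann. Henri Poincar\'e 8 (2007); arXiv:math/0603360.

\bibitem{CS10} N. Chernov and N. Sim\'anyi, \emph{Upgrading the local ergodic theorem for planar semi-dispersing billiards}, J. Stat. Phys. 139 (2010); arXiv:0705.4125.

\bibitem{FM} G. Forni and N. Moll, \emph{Cohomological equation for geodesic flows on flat surfaces}, arXiv:2510.18128.

\bibitem{GK} V. Guillemin and D. Kazhdan, \emph{Some inverse spectral results for negatively curved 2-manifolds}, Topology 19 (1980), 301--312.

\bibitem{KMS} S. Kerckhoff, H. Masur and J. Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. 124 (1986), 293--311.

\bibitem{NT} A. Ni and Y. Tong, \emph{Recursive divergence formulas for perturbing unstable transfer operators and physical measures}, arXiv:2108.13863.

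\bibitem{OA} OpenAI, \emph{Ergodicity of triangular billiards with an irrational angle}, preprint (September 2026), github.com/openai/math.

\bibitem{R} D. Ruelle, \emph{Differentiation of SRB states}, Comm. Math. Phys. 187 (1997), 227--241.

\bibitem{S99} N. Sim\'anyi, \emph{Ergodicity of hard spheres in a box}, Ergodic Theory Dynam. Systems 19 (1999), 741--766.

\bibitem{S02} N. Sim\'anyi, \emph{The complete hyperbolicity of cylindric billiards}, Ergodic Theory Dynam. Systems 22 (2002), 281--302.

\bibitem{S03} N. Sim\'anyi, \emph{Upgrading the theorem on local ergodicity}, arXiv:math/0302108.

\bibitem{S09} N. Sim\'anyi, \emph{Conditional proof of the Boltzmann--Sinai ergodic hypothesis}, Invent. Math. 177 (2009), 381--413.

\bibitem{S13} N. Sim\'anyi, \emph{Singularities and non-hyperbolic manifolds do not coincide}, Nonlinearity 26 (2013), 1703--1717.

\bibitem{SSz} N. Sim\'anyi and D. Sz\'asz, \emph{Non-integrability of cylindric billiards and transitive Lie group actions}, Ergodic Theory Dynam. Systems 20 (2000), 593--610.

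\bibitem{SC} Ya. G. Sinai and N. Chernov, \emph{Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls}, Russian Math. Surveys 42 (1987), 181--207.

\bibitem{Sm} G. Smirnov, \emph{First integrals of dense hard-ball gases}, arXiv:2608.29694.

\end{thebibliography}

\end{document}
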